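\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RB}{\mathrm{REV}_B}
\newcommand{\RD}{\mathrm{REV}_D}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks

\begin{document}
\title{Bayesian versus Dominant-Strategy Auctions for Correlated Items}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how much revenue a seller loses by insisting on dominant strategies, when bidders are independent but each bidder's values are correlated across items. Tang and Wang solved the Bayesian problem for two negatively correlated items. They also exhibited one instance in which every dominant-strategy incentive compatible (DIC), {\em ex post} individually rational auction earns strictly less. The size of this loss was not determined, and the known constant bounds on it restrict the correlation between items.

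In this paper, we first find the optimal DIC auction for their setting in closed form. With two or more i.i.d.\ bidders, the loss is positive for every distribution with a continuous positive density. When the two values have a constant sum, the supremum of the ratio between the two optimal revenues is exactly $11/9$.

We then allow any number of items and any correlation among them. For additive bidders the ratio is at most $2.65$. This improves the factor $8$ known for independent items, and removes the independence assumption. Beyond additive valuations the ratio is unbounded, even for i.i.d.\ bidders. With $n$ bidders its worst case is $\Theta(\sqrt{\log n})$ for XOS valuations, $\Theta(\log n)$ for subadditive valuations, and $(1+o(1))\ln n$ for general monotone valuations.
\end{abstract}

\section{Introduction}

A monopolist sells several items to $n$ bidders with independent types. A bidder's values for different items may be correlated. Let $\RB$ be the optimal revenue under Bayesian incentive compatibility (BIC) and interim individual rationality (IR). Let $\RD$ be the optimal revenue under DIC and {\em ex post} IR. Tang and Wang \cite{TW} characterized the optimal BIC auction for two items whose values satisfy $v_i^1+av_i^2=b$. For two uniform bidders and $a=b=1$, they proved that $\RD<\RB=29/24$.

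We obtain the optimal DIC auction for this setting, allowing non-identical bidders. It sells the items to two different bidders when their virtual values together exceed the value of a lottery that all types value equally. Otherwise it sells that lottery and auctions what is left. In the instance above, $\RD=26/24$. The separation extends to all i.i.d.\ instances with a continuous positive density and $n\ge2$. For $a=1$ the worst-case ratio $\RB/\RD$ is exactly $11/9$.

Our main result, Theorem~\ref{thm:main}, says how far the separation can go under arbitrary correlation. For additive bidders, $\RB\le2.65\,\RD$, whatever the numbers of bidders and items. For XOS, subadditive and general valuations the ratio is unbounded, and we determine its order of growth in each class. For general valuations we also determine the leading constant. We have not determined the best constant for additive bidders, which lies between $1.246$ and $2.65$, or the best constant in the two-item setting when $a>1$.

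To see where the difficulty lies, recall how such bounds are proved for independent items \cite{Yao15,CDW,CZ}. One shows that item prices and entry fees approximate $\RB$, and observes that these simple mechanisms are DIC. With correlated items this route is closed. Even for one additive bidder, menus of bounded size guarantee no positive fraction of the optimal revenue \cite{BCKW,HN}.

We therefore start from the interim menus of a given BIC auction. The first difficulty is that the bidders' favorite entries may not be feasible together. The second is that, once entries are trimmed to restore feasibility, a bidder may switch to a much cheaper one. We handle both with a VCG auction that treats discounted menu prices as the seller's costs. Integrating over the discount bounds the Bayesian revenue in terms of $\RD$ and the value lost in trimming. For additive bidders, second-price auctions recover that value.

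The unbounded separations rest on what a bidder may know. We design valuations for which a high type profits from imitating a low type only if he correctly guesses part of another bidder's report. In a Bayesian auction the guess almost always fails. A DIC auction must withstand the correct guess.

\subsection{Related work}

Manelli and Vincent \cite{MV} and Gershkov et al.\ \cite{GGKMS} prove equivalence of BIC and DIC for one-dimensional linear types. This equivalence preserves interim utilities, but need not preserve {\em ex post} IR. Loertscher and Muir \cite{LM} solve a Hotelling model close to that of \cite{TW} by a saddle point argument. The pooling of middle types in these papers goes back to work such as Lu and Robert \cite{LR}. Our formula for $\RB$ in Section~\ref{sec:line} recasts this known solution. The DIC auction there is related to the broker's mechanism of Myerson and Satterthwaite \cite{MS}.

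For additive bidders with {\em independent} items, Yao \cite{Yao15} proves $\RB\le9\,\RD$, and Cai, Devanur and Weinberg \cite{CDW} obtain the factor $8$. Yao \cite{Yao17} computes both revenues for two items with two-point i.i.d.\ values, and gives an example with a $2\%$ gap. Further exact DIC optima for independent items appear in \cite{LLW,OM}. Still for independent items, the ratio is $O(1)$ for XOS valuations \cite{CZ} and $O(\log\log m)$ for subadditive valuations on $m$ items \cite{DKL}. Cai and Oikonomou \cite{CO} allow dependent items, with a factor that grows with the dependence. To our knowledge, no constant bound was known for additive bidders under arbitrary correlation across items. Fu, Liaw, Lu and Tang \cite{FLLT} obtain unbounded gaps when the {\em bidders} are correlated.

We borrow several tools. Affine maximizers are due to Roberts \cite{Rob}, and Likhodedov and Sandholm \cite{LS} use them for logarithmic revenue approximations. Discounting a menu to protect its revenue is a standard device \cite{BBHM,Yao15}. The split into low and high types in Section~\ref{sec:general} follows the core--tail method of Li and Yao \cite{LY}. Value scales with inversely proportional probabilities drive the examples of \cite{BCKW,HN}, as well as ours.

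\section{Setting}

There are $n$ bidders and a finite set $M$ of items. The type of bidder $i$ is a monotone valuation $v_i:2^M\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$. Types are drawn independently from arbitrary Borel distributions. A valuation is {\em additive} if $v(S)=\sum_{j\in S}v^j$. It is {\em XOS} if it is a maximum of nonnegative additive valuations, and {\em subadditive} if $v(S\cup S')\le v(S)+v(S')$.

An auction maps reports to payments and a lottery $\mu$ over allocations of disjoint bundles. Items may stay unsold. We write $v_i(\mu)$ for the expected value of bidder $i$'s bundle, and utility is value minus payment. The auction is DIC and {\em ex post} IR if, for all reports of the others, truth-telling is optimal and gives nonnegative utility. It is BIC and interim IR if this holds in expectation over the others' types. As in \cite{TW,Yao15}, utilities are averaged over the auction's own randomness. The quantities $\RD$ and $\RB$ are the suprema of expected revenue over these two classes.

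\begin{definition}
In a BIC auction, $x_i(v_i)$ denotes the interim lottery over bundles for report $v_i$, and $p_i(v_i)$ the interim payment. The interim utility is $u_i(v_i)=v_i(x_i(v_i))-p_i(v_i)$.
\end{definition}

We may assume $p_i\ge0$. Indeed, BIC gives $u_i\ge-\inf p_i$, so if this infimum is negative we can subtract it from all of $i$'s payments. As in \cite{TW}, the auction can then be made {\em ex post} IR by charging the fraction $p_i(v_i)/v_i(x_i(v_i))$ of the realized reported value.

\begin{theorem}\label{thm:main}
For $n\ge2$ independent bidders, the least $C$ such that $\RB\le C\cdot\RD$ in every instance is
\begin{enumerate}
\item[(a)] between $1.246$ and $2.65$ for additive valuations;
\item[(b)] $\Theta(\sqrt{\log n})$ for XOS valuations;
\item[(c)] $\Theta(\log n)$ for subadditive valuations;
\item[(d)] $(1+o(1))\ln n$ for monotone valuations.
\end{enumerate}
The lower bounds in (b)--(d) hold for i.i.d.\ bidders. The lower bound in (a) uses two i.i.d.\ bidders, with any further bidders having value zero.
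\end{theorem}

Sections~\ref{sec:line} and~\ref{sec:add} prove (a). Sections~\ref{sec:general} and~\ref{sec:ex} prove the upper and lower bounds in (b)--(d).

\subsection{Myerson's lemma}

Let $t\in[0,1]$ have distribution $F$ with a continuous positive density $f$. Its ironed virtual value is the derivative, at $q=1-F(t)$, of the concave hull of $qF^{-1}(1-q)$. It is continuous and nondecreasing, negative at $t=0$, and equal to $1$ at $t=1$. For $t<1$ it is less than $t$: it equals either $t-(1-F(t))/f(t)$ or the slope of an ironing chord, and such a slope is at most the lower endpoint of the ironed interval of types. Let $\phi(t)$ be its positive part.

\begin{lemma}[\cite{Mye}]\label{lem:mye}
For every bounded nondecreasing $y\ge0$,
$$\E\Big[ty(t)-\int_0^ty\Big]\le\E[\phi(t)y(t)].$$
Equality holds if $y$ is a function of $\phi$ that vanishes where $\phi=0$. Moreover, for $s\in[0,1]$,
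$$\max_r\,(r-s)\Pr[t\ge r]=\E(\phi(t)-s)^+.$$
\end{lemma}

Define $\psi$ so that $1-\psi(t)$ is the positive part of the ironed virtual value of the variable $1-t$. Then $\phi$ and $\psi$ are continuous nondecreasing maps of $[0,1]$ onto itself, and $\phi(t)<t<\psi(t)$ on $(0,1)$. Also $\phi=0$ near $0$ and $\psi=1$ near $1$.

\section{Warm-up: the negatively correlated case}\label{sec:line}

We rescale the model of \cite{TW} so that $b=a\ge1$. Bidder $i$ is additive, with values $(at_i,1-t_i)$ for two items. The type $t_i$ has a continuous positive density on $[0,1]$, with associated functions $\phi_i,\psi_i$. The lottery with item probabilities $(1/a,1)$ is worth $1$ to every type.

\subsection{Revenue formula}

Consider one bidder who receives the items with probabilities $q^1(t),q^2(t)$. His value is $q^2+ty$, where $y=aq^1-q^2$. We call $y$ the {\em slope}, and write $y^+,y^-\ge0$ for its positive and negative parts.

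\begin{lemma}\label{lem:one}
The rule has incentive compatible, IR payments if and only if $y$ is nondecreasing. The expected payment is then at most
\begin{equation}\label{eq:one}
\E[q^2+\phi y^+-\psi y^-].
\end{equation}
The bound is attained if $y^+$ is a function of $\phi$ vanishing where $\phi=0$, and $y^-$ is a function of $\psi$ vanishing where $\psi=1$.
\end{lemma}
\begin{proof}
Incentive compatibility says that the utility is convex with subgradient $y$. The function $u(t)=\int_0^ty^++\int_t^1y^-$ has this subgradient and minimum zero, so it is the smallest IR utility. The corresponding payment is
\begin{equation}\label{eq:pay}
q^2+\Big[ty^+-\int_0^ty^+\Big]+\Big[(1-t)y^--\int_t^1y^-\Big]-y^-.
\end{equation}
Apply Lemma~\ref{lem:mye} to $t$ in the first bracket and to $1-t$ in the second.
\end{proof}

\subsection{The optimal DIC auction}

Let $\Phi=\max_i\phi_i(t_i)$ and $\Psi=\min_i\psi_i(t_i)$. Let $i^*$ and $k^*$ be the smallest indices attaining $\Phi$ and $\Psi$, respectively. The auction is as follows.
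\begin{itemize}
\item If $\Phi>\Psi$, give item 1 to $i^*$ and item 2 to $k^*$. These bidders differ, since $\phi_i\le\psi_i$.
\item Otherwise give the lottery $(1/a,1)$ to bidder 1. If $\Phi>0$, also give the remaining probability $1-1/a$ of item 1 to $i^*$.
\end{itemize}
Each bidder pays (\ref{eq:pay}), computed with the other reports fixed.

\begin{theorem}\label{thm:dic}
This auction is optimal among DIC and {\em ex post} IR auctions, and
$$\RD=\E[a\Phi+1-\min(\Phi,\Psi)].$$
\end{theorem}
\begin{proof}
In any DIC and {\em ex post} IR auction, Lemma~\ref{lem:one} applies to bidder $i$ for each fixed $t_{-i}$. Put $z_i=\min(aq_i^1,q_i^2)$ and $Z=\sum_iz_i\in[0,1]$. Feasibility gives $\sum_iy_i^+\le a-Z$ and $\sum_iy_i^-\le1-Z$. Since $q_i^2=z_i+y_i^-$,
$$\sum_i(q_i^2+\phi_iy_i^+-\psi_iy_i^-)\le Z+\Phi(a-Z)+(1-\Psi)(1-Z)\le a\Phi+1-\min(\Phi,\Psi).$$
Our auction attains the right side at every profile. In it,
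\begin{align*}
y_i^+&=\one[i=i^*]\Big((a-1)\one[\phi_i>0]+\one[\phi_i>\min_{k\ne i}\psi_k]\Big),\\
y_i^-&=\one[i=k^*]\,\one[\psi_i<\max_{k\ne i}\phi_k].
\end{align*}
For fixed $t_{-i}$, the first is a nondecreasing function of $\phi_i$ that vanishes at $0$. The second is a nonincreasing function of $\psi_i$ that vanishes at $1$. Lemma~\ref{lem:one} gives DIC, {\em ex post} IR and equality in (\ref{eq:one}).
\end{proof}

\subsection{The size of the gap}

Now let there be $n\ge2$ i.i.d.\ bidders. For $s\in[0,1)$ put
$$\alpha(s)=\Pr[\phi>s],\qquad\beta(s)=\Pr[\phi\le s<\psi],\qquad\gamma(s)=\Pr[\psi\le s].$$
These sum to $1$, and all are positive for $s\in(0,1)$. Define
\begin{align*}
d&=a(1-(1-\alpha)^n)+1-(1-\gamma)^n+\beta^n,\\
P&=(\alpha+\beta)^n-\alpha^n-\beta^n,\qquad Q=a((\gamma+\beta)^n-\gamma^n)-\beta^n.
\end{align*}
Since $\Pr[\min(\Phi,\Psi)>s]=(1-\gamma)^n-\beta^n$, Theorem~\ref{thm:dic} reads $\RD=\int_0^1d(s)\,ds$. The next two lemmas are proved in the appendix.

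\begin{lemma}\label{lem:gap}
$\RB-\RD=\int_0^1\min(P,Q)\,ds$.
\end{lemma}

\begin{lemma}\label{lem:poly}
Let $a=1$. Put $\kappa=1$ if $n=2$, and $\kappa=4$ if $n\ge3$. For all $\alpha,\beta,\gamma\ge0$ with sum $1$,
$$9\min(P,Q)\le2d+\kappa(\beta-\tfrac12).$$
\end{lemma}

For two uniform bidders and $a=1$, we have $\alpha=(1-s)/2$ and $\gamma=s/2$. Thus $\RD=13/12$ and the gap is $1/8$, which agrees with the value $\RB=29/24$ in \cite{TW}.

\begin{theorem}\label{thm:line}
For all $n\ge2$, $a\ge1$ and continuous positive densities, $\RB>\RD$. If $a=1$, then $\RB\le\frac{11}9\RD$, and the constant is best possible. For $a=7/5$ and $n=2$ the ratio can exceed $1.246$.
\end{theorem}
\begin{proof}
The first claim holds because $P,Q>0$ on $(0,1)$.

Lemma~\ref{lem:mye} gives $\int\alpha=\E\phi\ge\frac12\Pr[t\ge\frac12]$, and likewise $\int\gamma\ge\frac12\Pr[t\le\frac12]$. Hence $\int\beta\le\frac12$. For $a=1$, integrating Lemma~\ref{lem:poly} gives $9(\RB-\RD)\le2\,\RD$.

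For the lower bounds, fix $x\in(0,1)$ and define a distribution $F^*$ by
$$\Pr[t\ge r]=\frac{x^2}{r}\quad(x\le r\le1),\qquad\Pr[t\le r]=\frac{(1-x)^2}{1-r}\quad(0\le r\le x).$$
By Cauchy--Schwarz, $x^2/r+(1-x)^2/(1-r)\ge1$, so $r\Pr[t\ge r]\le x^2$ for all $r$. Therefore $\max_r(r-s)\Pr[t\ge r]=x^2(1-s)$.

Take distributions with smooth positive densities that converge weakly to $F^*$. The maximum just computed is continuous in the L\'evy metric. So, by Lemma~\ref{lem:mye}, the convex functions $s\mapsto\int_s^1\alpha$ converge to $x^2(1-s)$. Their derivatives then converge, that is, $\alpha\to x^2$ on $(0,1)$. By symmetry $\gamma\to(1-x)^2$. By bounded convergence, the ratio tends to $1+\min(P,Q)/d$ at these values.

Let $n=2$. For $a=1$ and $x=1/2$ we get $P=Q=1/4$ and $d=9/8$, so the limit is $11/9$. For $a=7/5$ and $x=7/12$ we get $P=Q=6860/12^4$ and $d=27870.4/12^4$, so the limit exceeds $1.246$.
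\end{proof}

\section{The additive case}\label{sec:add}

We return to arbitrary items and distributions. The goal of this section is the following.

\begin{theorem}\label{thm:add}
For independent additive bidders, $\RB\le2.65\,\RD$.
\end{theorem}

The proof has three steps. We first bound what a family of VCG auctions earns. We then relate this to the Bayesian revenue and a trimming loss. Finally we bound the loss. Only the last step uses additivity. From now on we assume $0<\RD<\infty$, since $\RD=0$ forces all values to vanish almost surely.

\subsection{Discounting}

A {\em range} is a nonempty closed set $\Omega$ of pairs $(\mu,\pi)$, where $\mu$ is a lottery over allocations and $\pi\in\mathbb R^n_{\ge0}$ is a vector of list prices. We require that a pair stays in $\Omega$ when any one bidder's bundle is emptied and his price is set to zero. For $\lambda>0$ and a profile $v$, let
$$W_\lambda(v)=\max_{(\mu,\pi)\in\Omega}\sum_i\big(v_i(\mu)-\lambda\pi_i\big).$$
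The maximum exists because the pairs with nonnegative objective form a nonempty compact set. It is nonincreasing in $\lambda$.

\begin{lemma}\label{lem:disc}
For every range and every $\lambda\in(0,1)$, $\E[W_\lambda-W_1]\le\RD\ln(1/\lambda)$.
\end{lemma}
\begin{proof}
Let $W_\lambda^{-i}$ be the same maximum with the $i$-th summand omitted. Consider the auction that selects the lexicographically first maximizer $(\mu,\pi)$ and charges bidder $i$
$$\lambda\pi_i+W_\lambda^{-i}-\sum_{k\ne i}\big(v_k(\mu)-\lambda\pi_k\big)\ \ge\ \lambda\pi_i.$$
Under any report, his utility is the objective at the selected pair, evaluated with his true valuation, minus $W_\lambda^{-i}$. So the auction is DIC. It is {\em ex post} IR because removing bidder $i$ shows $W_\lambda\ge W_\lambda^{-i}$. Hence $\lambda\E\sum_i\pi_i\le\RD$.

For $\lambda'>\lambda$ the same pair gives $W_\lambda-W_{\lambda'}\le(\lambda'-\lambda)\sum_i\pi_i$. Thus $\E[W_\lambda-W_{\lambda'}]\le(\lambda'/\lambda-1)\RD$. Summing over $h$ geometric steps from $\lambda$ to $1$ gives the bound $h(\lambda^{-1/h}-1)\RD$. Let $h\to\infty$.
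\end{proof}

\subsection{Satisfying feasibility}

Fix a BIC, interim IR auction with $p_i\ge0$, and a rate $\rho\in(0,1]$. At profile $v$, each bidder independently {\em claims} a bundle. With probability $\rho$ the claim is drawn from $x_i(v_i)$, and otherwise it is empty. A {\em trimming rule} sees $v$ and the claims, and deletes items from the claims until they are disjoint. Let $\ell_i(v)\ge0$ be the expected value that bidder $i$ loses through deletions, and let $\ell=\sum_i\ell_i$. The rule appears only in the analysis, so it need not be truthful.

We write $\E[X;A]$ for $\E[X\one_A]$.

\begin{lemma}\label{lem:trim}
For every trimming rule, every event $A$ of profiles, and every $\lambda\in(0,1)$,
$$\rho(1-\lambda)\,\E\Big[\sum_ip_i(v_i);A\Big]\le\RD\ln(1/\lambda)+\E[\ell;A].$$
\end{lemma}
\begin{proof}
Let $\Omega$ consist of all $(\mu,\pi)$ with $\pi\ge0$ such that
$$v_i'(\mu)-\pi_i\le\rho\,u_i(v_i')\quad\text{for every bidder $i$ and each of his types $v_i'$.}$$
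This is a range, since $u_i\ge0$. By definition, $W_1(v)\le\rho\sum_iu_i(v_i)$.

Let $\mu$ be the lottery of trimmed claims at $v$, and put $\pi_i=\rho p_i(v_i)$. Monotonicity and BIC give
$$v_i'(\mu)-\pi_i\le\rho\big(v_i'(x_i(v_i))-p_i(v_i)\big)\le\rho\,u_i(v_i').$$
So $(\mu,\pi)\in\Omega$, and
$$W_\lambda(v)\ge\rho\sum_iu_i(v_i)+\rho(1-\lambda)\sum_ip_i(v_i)-\ell(v).$$
Thus $\rho(1-\lambda)\sum_ip_i\le W_\lambda-W_1+\ell$ at every profile. Integrate over $A$, and use $W_\lambda-W_1\ge0$ and Lemma~\ref{lem:disc}.
\end{proof}

\subsection{Bounding the loss}

Let the bidders be additive. Take $\rho=1$, and leave each item with a claimant who values it most. Let $R_j$ be the supremum revenue of a second-price auction for item $j$ with an anonymous reserve. Selling the items separately shows that $\sum_jR_j\le\RD$.

\begin{lemma}\label{lem:loss}
$\E\,\ell\le0.674\sum_jR_j$.
\end{lemma}
\begin{proof}
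Fix item $j$. We may assume $R_j>0$ and rescale so that $R_j=1$. For $z>0$, let $G_1(z)$ and $G_2(z)$ be the probabilities that at least one, and at least two, of the values $v_i^j$ exceed $z$. The auction with reserve $z$ shows that
\begin{equation}\label{eq:res}
zG_1(z)+\int_z^\infty G_2\le1.
\end{equation}
Let $r_i$ be the probability that $v_i^j>z$ and $i$ receives $j$ in the BIC auction. These events are disjoint, so $r:=\sum_ir_i\le G_1(z)$.

The number $N$ of claimants of $j$ with value above $z$ is a sum of independent indicators with means $r_i$. The expected loss on item $j$ is $\int_0^\infty g$, where
$$g(z)=\E(N-1)^+=r-1+\prod_i(1-r_i)=\sum_ir_i\Big(1-\prod_{k<i}(1-r_k)\Big).$$
These expressions give
\begin{equation}\label{eq:g}
g\le r-1+e^{-r}\le1/e,\qquad g\le\sum_{k<i}r_kr_i\le G_1^2/2.
\end{equation}

We also claim that $g\le G_2$. Let $h_i$ be the probability that $v_k^j>z$ for some $k<i$. Then $g\le\sum_ir_ih_i$, and $h_i$ is nondecreasing in $i$. Let $I$ be the largest index with $v_I^j>z$, if there is one. Whenever the BIC auction gives $j$ to a bidder $i$ with value above $z$, we have $i\le I$. Hence
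$$g\le\sum_ir_ih_i\le\sum_i\Pr[I=i]\,h_i=G_2.$$
The equality holds because the event $I=i$ is independent of the bidders before $i$.

Put $J(z)=1-\int_z^\infty g$. By (\ref{eq:res}), $J(z)\ge zG_1(z)\ge0$ and $J(\infty)=1$. By (\ref{eq:g}), $J'=g\le J^2/(2z^2)$ almost everywhere. On the interval where $J>0$, integrating $(-1/J)'\le1/(2z^2)$ up to infinity gives $J(z)\ge2z/(2z+1)$. By continuity this interval is all of $(0,\infty)$. So $\int_z^\infty g\le1/(2z+1)$, and splitting at $z=2/3$ gives
$$\int_0^\infty g\le\frac2{3e}+\frac37<0.674.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:add}]
Apply Lemma~\ref{lem:trim} with $A$ the set of all profiles, and then Lemma~\ref{lem:loss}:
$$(1-\lambda)\RB\le\RD\ln(1/\lambda)+0.674\sum_jR_j.$$
At $\lambda=3/8$ this gives $\RB\le\frac85\big(\ln\frac83+0.674\big)\RD\le2.65\,\RD$.
\end{proof}

\section{The general case}\label{sec:general}

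\begin{theorem}\label{thm:up}
For monotone valuations and every $\epsilon\in(0,1)$,
$$\RB\le\frac{3+\ln(n/\epsilon)}{1-\epsilon}\,\RD.$$
In particular $\RB\le(\ln n+\ln\ln n+O(1))\RD$ for $n\ge3$. For XOS valuations, $\RB=O(\sqrt{\log n})\,\RD$.
\end{theorem}

Fix a BIC auction as before and put $T=\RD/\epsilon$. Call bidder $i$ {\em low} if $v_i(M)<T$, and {\em high} otherwise. Let $A$ be the event that all bidders are low. Offering the grand bundle at price $T$ to the bidders in turn shows that $\Pr[A]\ge1-\epsilon$.

\begin{lemma}\label{lem:high}
$\sum_i\E[p_i;\,i\text{ high}]\le2\,\RD/(1-\epsilon)$.
\end{lemma}
\begin{proof}
The sum is at most $T\sum_i\Pr[i\text{ high}]+\sum_i\E[p_i;p_i>T]$. By independence,
$$(1-\epsilon)\sum_i\Pr[i\text{ high}]\le\Pr[\text{exactly one bidder is high}]\le\epsilon.$$
So the first term is at most $\RD/(1-\epsilon)$.

For the second term, visit the bidders in order and stop at the first purchase. Offer bidder $i$ the closure of the set of his interim entries $(x_i,p_i)$ with $p_i>T$, breaking ties in favor of his own entry. This is DIC and {\em ex post} IR. Low bidders never buy, so $i$ is reached with probability at least $1-\epsilon$, independently of his type. If he is reached and $p_i(v_i)>T$, he buys his own entry. So the second term is also at most $\RD/(1-\epsilon)$.
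\end{proof}

\begin{lemma}\label{lem:low}
Let $V=\sum_i\E[v_i(x_i(v_i));\,i\text{ low}]$. Then $V\le(1+\ln(n/\epsilon))\RD/(1-\epsilon)$.
\end{lemma}
\begin{proof}
Let $\mathrm{OPT}(v)$ be the maximum welfare. The quantity $V$ is at most the expected maximum welfare of the low bidders. Resampling each high bidder conditionally on being low can only increase that welfare. Hence $V\le\E[\mathrm{OPT}\mid A]$.

Use the range of all $(\mu,\pi)$ with $\pi_i\ge T\Pr_\mu[i\text{ gets a nonempty bundle}]$, and take $\lambda=\epsilon/n$. On $A$ we have $W_1=0$ and $W_\lambda\ge\mathrm{OPT}-n\lambda T=\mathrm{OPT}-\RD$. Lemma~\ref{lem:disc} gives $\E[\mathrm{OPT};A]\le(1+\ln(n/\epsilon))\RD$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:up}]
By interim IR, low bidders pay at most $V$ in expectation. The two lemmas give the first bound, and $\epsilon=1/\ln n$ gives the second.

For XOS valuations take $\epsilon=\lambda=1/2$, and trim by deleting every item that is claimed more than once. Fix $v_i$ and the claim $S$ of bidder $i$. Choose an additive valuation below $v_i$ that agrees with it on $S$. Since the BIC auction is feasible, each item is claimed by another bidder with probability at most $\rho$, over the others' types and claims. So $i$ loses at most $\rho v_i(S)$ in expectation, and $\E[\ell_i\mid v_i]\le\rho^2v_i(x_i(v_i))$. Thus $\E[\ell;A]\le\rho^2V$.

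By independence, $\E[p_i;A]\ge\frac12\E[p_i;i\text{ low}]$. Lemma~\ref{lem:trim} now yields
$$\frac\rho4\sum_i\E[p_i;\,i\text{ low}]\le\RD\ln2+\rho^2V.$$
Choose $\rho=(1+\ln2n)^{-1/2}$ and apply Lemmas~\ref{lem:high} and~\ref{lem:low}.
\end{proof}

\section{Examples where BIC exceeds DIC by an unbounded factor}\label{sec:ex}

\begin{theorem}\label{thm:lb}
There are instances with $n$ i.i.d.\ bidders and finitely many types in which $\RB/\RD$ is at least $(1-o(1))\ln n$ for monotone valuations, at least $(\frac12-o(1))\ln n$ for subadditive valuations, and $\Omega(\sqrt{\log n})$ for XOS valuations.
\end{theorem}

The three examples share one construction. We describe and analyze it first, and choose the items at the end.

\subsection{Types and tickets}

The parameters are $\epsilon\in(0,1)$, $\delta\in(0,1]$ and an integer $L\ge1$. For $0\le l\le L$, put $w_l=(1-\epsilon)^{-l}$ and fix an integer $N_l\ge\min(n,4n/w_l)$. Let $\Lambda=\lceil2Ln^3w_L\rceil$. Let $\mathcal G$ be the family of subsets of $\{1,\dots,\Lambda\}$ of size at most $n$. Write $e_g$, for $g\in\mathcal G$, for the unit vectors of the group $\mathbb Z_{L+1}^{\mathcal G}$.

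A type $t=(l,k,\eta)$ has three independent parts. The {\em level} $l\in\{0,\dots,L\}$ satisfies $\Pr[\text{level}\ge l]=1/w_l$. The {\em key} $k\in\{1,\dots,\Lambda\}$ and the {\em name} $\eta\in\mathbb Z_{L+1}^{\mathcal G}$ are uniform. Each level $l<L$ has probability $\epsilon/w_l$, so the mean of $w_l$ is $1+\epsilon L$.

\begin{definition}
A {\em ticket} is a pair $(t',\omega)$, where $t'=(l',k',\eta')$ is a type, $k'\in\omega\in\mathcal G$, and $|\omega|\le N_{l'}$. Its level is $l'$, its key is $k'$ and its {\em list} is $\omega$. Type $t=(l,k,\eta)$ {\em accepts} this ticket if $t'=t$, or if $k'=k$, $l'<l$ and
$$\eta-\eta'=e_{g_1}+\dots+e_{g_{l-l'}},$$
where at least one $g_h$ meets $\omega\setminus\{k\}$.
\end{definition}

The sets $g_h$ are the guesses mentioned in the introduction. Since $l-l'\le L$, they are determined by $t$ and $t'$, up to order.

Each ticket $\tau$ will be realized as a set of items. It comes with a monotone score $\chi(\tau,S)\in[0,1]$, which depends only on $S\cap\tau$ and vanishes when this set is empty. We require three properties.
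\begin{enumerate}
\item[(T1)] Tickets of different levels are disjoint. So are tickets with the same level and list but different keys.
\item[(T2)] $\chi(\tau,\tau)=1$, and $\chi(\tau,\tau')=0$ for all tickets $\tau'\ne\tau$.
\item[(T3)] If $Z$ tickets of level $l$ with distinct lists have positive scores on $Z$ respective disjoint bundles, then $Z\le Z_l$.
\end{enumerate}
The numbers $Z_l$ will depend on the realization. We add $n$ spare items that belong to no ticket. The valuation of type $t=(l,k,\eta)$ is
$$v_t(S)=w_l\Big((1-\delta)\one[S\ne\emptyset]+\delta\max_{\tau\text{ accepted by }t}\chi(\tau,S)\Big).$$
By (T2), distinct types have distinct valuations.

\subsection{The two revenues}

\begin{lemma}\label{lem:bic}
$\RB\ge\frac12\delta n(1+\epsilon L)$. If every $N_l=n$, the factor $\frac12$ can be replaced by $1-n/\Lambda$.
\end{lemma}
\begin{proof}
Give every bidder a spare item. Let $\omega_l$ be the set of keys reported with level $l$. Serve a bidder who reports $t=(l,k,\eta)$ if nobody else reports key $k$ and $|\omega_l|\le N_l$. A served bidder gets the ticket $(t,\omega_l)$ and pays $\delta w_l$. This is feasible by (T1).

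Fix any report of a bidder, with the others truthful. His key is repeated with probability at most $n/\Lambda\le1/4$. The list is too long with probability at most $1/4$ by Markov's inequality, and never if $N_l\ge n$. So he is served with probability at least $1/2$, and at least $1-n/\Lambda$ if $N_l=n$. This gives the stated revenue under truth-telling.

A truthful bidder of level $l$ always has utility $(1-\delta)w_l\ge0$. If he lies, he accepts the ticket he receives only if another bidder's key lies in $\bigcup_hg_h$. This is a fixed set of at most $Ln$ keys, so the probability is at most $Ln^2/\Lambda$. By (T2), his expected value exceeds $(1-\delta)w_l$ by at most $\delta w_LLn^2/\Lambda\le\delta/2$. His expected payment is at least $\delta/2$. So the auction is BIC.
\end{proof}

\begin{lemma}\label{lem:dicub}
$\RD\le n+1+\frac\delta\epsilon\sum_{l<L}w_lZ_l$.
\end{lemma}
\begin{proof}
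Consider a DIC and {\em ex post} IR auction. Profiles with a repeated key contribute at most $nw_L\cdot n^2/\Lambda\le1$ to its revenue. So condition on distinct keys.

Say that a bidder of type $t$ with bundle $S$ is {\em isolated} if $\chi((t,\omega),S)>0$ for some list $\omega$ that contains no other bidder's key. The witnessing lists of different isolated bidders are distinct, because each contains its owner's key. By (T3), at most $Z_l$ bidders of level $l$ are isolated in any allocation.

Fix a bidder, his key $k$, and the types of the others. Let $g$ be the set of their keys. His name can be written as $\eta+le_g$, where $l$ is his level and $\eta$ is uniform and independent of $l$. Condition also on $\eta$. His possible types now form a chain
$$t_l=(l,k,\eta+le_g),\qquad 0\le l\le L.$$
By the definition of acceptance, $t_{l+1}$ accepts every ticket that $t_l$ accepts, except possibly the tickets $(t_l,\omega)$ with $\omega\cap g=\emptyset$.

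For the truthful report $t_l$, let $p_l$ be the expected payment, $w_ly_l$ the expected value, and $z_l$ the probability of being isolated. Then $t_{l+1}$ values the lottery of $t_l$ at no less than $w_{l+1}(y_l-\delta z_l)$. IR and DIC give
$$p_0\le y_0,\qquad p_{l+1}-p_l\le w_{l+1}(y_{l+1}-y_l+\delta z_l).$$
The expected payment on the chain is therefore
$$p_0+\sum_{l<L}\frac{p_{l+1}-p_l}{w_{l+1}}\le y_L+\delta\sum_{l<L}z_l\le1+\frac\delta\epsilon\sum_{l<L}w_l\Pr[\text{level $l$ and isolated}].$$
Average over $\eta$ and over the others' levels and names. Then sum over bidders and use the bound $Z_l$.
\end{proof}

\subsection{Choosing the items}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $n$ be large.

{\em Monotone and subadditive valuations.} Take $N_l=n$. Create one item for each ticket, and one for each pair of tickets with the same level and different lists. A ticket consists of the items that mention it. Put $\chi(\tau,S)=\one[\tau\subseteq S]$. Then (T1)--(T3) hold with $Z_l=1$.

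Take $\epsilon=1/\ln n$, and let $L$ be the largest integer with $w_L\le\epsilon^3n$. Then $\epsilon L=(1-o(1))\ln n$ and $\sum_{l<L}w_l\le w_L/\epsilon$. Lemmas~\ref{lem:bic} and~\ref{lem:dicub} give
$$\RB\ge(1-o(1))\,\delta n\ln n,\qquad\RD\le n+1+\epsilon n.$$
The choice $\delta=1$ proves the first claim. For $\delta=1/2$, every nonempty bundle has value in $[w_l/2,w_l]$, so the valuations are subadditive. This proves the second claim.

{\em XOS valuations.} Take $\epsilon=1/2$, $L=\lfloor\frac12\log_2n\rfloor$, $\delta=L^{-1/2}\le1/4$ and $N_l=\lceil4n/w_l\rceil\le5n/w_l$. Each level $l$ has its own items, which are the points of a finite uniform probability space. This space carries a uniform variable $X_\omega\in\{1,\dots,N_l\}$ for each list and a fair coin for each ticket of level $l$, all independent. A ticket with key $k$ and list $\omega$ is the event that its coin shows heads and $X_\omega$ equals the rank of $k$ in $\omega$. It has probability $\xi=1/(2N_l)$. Put
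$$\chi(\tau,S)=\frac1\delta\Big(\frac{|S\cap\tau|}{|\tau|}-(1-\delta)\Big)^+.$$
Then $v_t/w_l$ is the maximum of the additive functions $(1-\delta)\one[j\in S]$, for items $j$, and $|S\cap\tau|/|\tau|$, for accepted tickets $\tau$. So $v_t$ is XOS. Property (T1) is immediate. Property (T2) holds because a ticket covers at most half of any other.

We claim that (T3) holds with $Z_l=\lceil4\delta/\xi\rceil$. Otherwise there are $Z=Z_l+1$ tickets with distinct lists whose union has probability more than $Z\xi(1-\delta)$. These tickets are independent events. Also $(Z-1)\xi\ge4\delta$ and $(Z-2)\xi\le1$. By Bonferroni's inequality the union has probability at most
$$Z\xi-\binom Z2\xi^2+\binom Z3\xi^3=Z\xi\Big[1-\frac{(Z-1)\xi}2\Big(1-\frac{(Z-2)\xi}3\Big)\Big]\le Z\xi\Big(1-\frac{4\delta}3\Big),$$
a contradiction.

Thus $w_lZ_l\le40\delta n+w_l$. Since $\sum_{l<L}w_l\le\sqrt n$, Lemma~\ref{lem:dicub} gives
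$$\RD\le n+1+80\delta^2Ln+\sqrt n=O(n).$$
Lemma~\ref{lem:bic} gives $\RB\ge n\sqrt L/4$, which proves the third claim.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BBHM} M.-F. Balcan, A. Blum, J. Hartline and Y. Mansour. Mechanism design via machine learning. FOCS 2005.
\bibitem{BCKW} P. Briest, S. Chawla, R. Kleinberg and S. M. Weinberg. Pricing lotteries. {\em J. Econ. Theory}, 2015.
\bibitem{CDW} Y. Cai, N. Devanur and S. M. Weinberg. A duality based unified approach to Bayesian mechanism design. STOC 2016.
\bibitem{CO} Y. Cai and A. Oikonomou. On simple mechanisms for dependent items. EC 2021.
\bibitem{CZ} Y. Cai and M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC 2017.
\bibitem{DKL} P. D\"utting, T. Kesselheim and B. Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. FOCS 2020.
\bibitem{FLLT} H. Fu, C. Liaw, P. Lu and Z. G. Tang. The value of information concealment. SODA 2018.
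\bibitem{GGKMS} A. Gershkov, J. Goeree, A. Kushnir, B. Moldovanu and X. Shi. On the equivalence of Bayesian and dominant strategy implementation. {\em Econometrica}, 2013.
\bibitem{HN} S. Hart and N. Nisan. Selling multiple correlated goods: revenue maximization and menu-size complexity. {\em J. Econ. Theory}, 2019.
\bibitem{LY} X. Li and A. C.-C. Yao. On revenue maximization for selling multiple independently distributed items. {\em PNAS}, 2013.
\bibitem{LS} A. Likhodedov and T. Sandholm. Approximating revenue-maximizing combinatorial auctions. AAAI 2005.
\bibitem{LLW} B. Liu, Z. Liu and Z. Wang. Optimal multi-item auctions with i.i.d.\ values. arXiv:2610.11051, 2026.
\bibitem{LM} S. Loertscher and E. Muir. Optimal Hotelling auctions. Working paper, 2024.
\bibitem{LR} H. Lu and J. Robert. Optimal trading mechanisms with ex ante unidentified traders. {\em J. Econ. Theory}, 2001.
\bibitem{MV} A. Manelli and D. Vincent. Bayesian and dominant-strategy implementation in the independent private-values model. {\em Econometrica}, 2010.
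\bibitem{Mye} R. Myerson. Optimal auction design. {\em Math. Oper. Res.}, 1981.
\bibitem{MS} R. Myerson and M. Satterthwaite. Efficient mechanisms for bilateral trading. {\em J. Econ. Theory}, 1983.
\bibitem{OM} G. Okada and S. Mikami. Revenue-optimal auctions for two additive bidders with two uniformly valued items. arXiv:2611.38727, 2026.
\bibitem{Rob} K. Roberts. The characterization of implementable choice rules. In {\em Aggregation and Revelation of Preferences}, 1979.
\bibitem{TW} P. Tang and Z. Wang. Optimal auctions for negatively correlated items. EC 2016. arXiv:1603.00562.
\bibitem{Yao15} A. C.-C. Yao. An $n$-to-1 bidder reduction for multi-item auctions and its applications. SODA 2015.
\bibitem{Yao17} A. C.-C. Yao. Dominant-strategy versus Bayesian multi-item auctions: maximum revenue determination and comparison. EC 2017.
\end{thebibliography}

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:gap}}
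\begin{proof}
Let $K(p)=1+a(1-(1-p)^n)-p^n$, a concave function. Then $K(\alpha)=d+P$ and $K(1-\gamma)=d+Q$. So we must show that $\RB=\int_0^1\min(K(\alpha),K(1-\gamma))\,ds$.

For $s\in[0,1)$, let $\sigma(s)$ be the average of $K'$ over $[\alpha(s),1-\gamma(s)]$, an interval of length $\beta(s)>0$. Both endpoints are nonincreasing and right-continuous in $s$. So $\sigma$ is nondecreasing and right-continuous. As $s\to1$ the interval tends to $[0,w]$, where $w=\Pr[\psi=1]\in(0,1)$ and hence $K(w)>K(0)$. Therefore $c=\min\{s:\sigma(s)\ge0\}$ exists in $[0,1)$.

Let $\theta(t)$ be the median of $\phi(t)$, $c$ and $\psi(t)$. Then $\Pr[\theta>s]$ equals $1-\gamma(s)$ for $s<c$, and $\alpha(s)$ for $s\ge c$. Since $\phi\le\theta\le\psi$, the bound (\ref{eq:one}) is at most $\E[a\theta q^1+(1-\theta)q^2]$. Applying this to the interim rules gives
\begin{equation}\label{eq:bic}
\RB\le\E\big[a\max_i\theta(t_i)+1-\min_i\theta(t_i)\big]=\int_0^1K(\Pr[\theta>s])\,ds.
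\end{equation}
By the choice of $c$, the right side is the required integral.

To attain it we mix two rules, following \cite{TW}. Suppose first that $c>0$. Both rules rank the bidders by $\theta$, and give item 1 to the highest and item 2 to the lowest. Within the class $\theta=c$, the first rule ranks the types with $\psi=c$ below the rest. The second ranks the types with $\phi=c$ above the rest. Other ties are broken uniformly.

A tie class occupying an interval of quantiles $p=1-F(t)$ has interim slope equal to the average of $a(1-p)^{n-1}-p^{n-1}=K'(p)/n$ over that interval. So the types with $\phi<c<\psi$ have slope $\sigma(c)/n\ge0$ under the first rule and $\sigma(c-)/n\le0$ under the second. Mix the rules to make this slope zero.

The resulting slope $y$ is nondecreasing. Its positive part is a function of $\phi$ supported on $\{\phi\ge c\}$, where $\theta=\phi$. Its negative part is a function of $\psi$ supported on $\{\psi\le c\}$, where $\theta=\psi$. By Lemma~\ref{lem:one}, equality holds in (\ref{eq:bic}).

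If $c=0$, then $\theta=\phi$. Rank by $\theta$ with uniform ties. The class $\phi=0$ has slope $\sigma(0)/n\ge0$. Withhold item 1 from this class with the probability that makes its slope zero. This does not change $\E[a\theta q^1+(1-\theta)q^2]$, and Lemma~\ref{lem:one} again gives equality.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:poly}}
\begin{proof}
By symmetry assume $\alpha\le\gamma$. It suffices to show that $\Delta=9P-2d+\kappa(\frac12-\beta)\le0$. For fixed $\beta$, $P$ is convex and $d$ is concave in $\alpha$. So we need only check $\alpha=0$ and $\alpha=\gamma$.

At $\alpha=0$ we have $P=0$ and $d=1$, so $\Delta\le-2+\kappa/2\le0$. At $\alpha=\gamma=p\in[0,\frac12]$,
$$\Delta=13(1-p)^n-9p^n-11(1-2p)^n-4+\kappa(2p-\tfrac12).$$
For $n=2$ this equals $-40(p-\frac14)^2$. For $n=3$, put $h=p-\frac14\le\frac14$. Then
$$\Delta=-\tfrac1{32}+\tfrac78h-\tfrac{87}2h^2+66h^3\le-\tfrac1{32}+\tfrac78h-27h^2<0,$$
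because the last quadratic has negative discriminant.

For $n\ge4$, put $w=(1-p)^n$. Convexity of $x^n$ gives $(1-2p)^n\ge w^2-np^2(1-p)^{2n-2}$. Also $np(1-p)^{n-1}\le(1-\frac1n)^{n-1}\le\frac{27}{64}$. Hence $11np^2(1-p)^{2n-2}\le\frac{11}4(\frac{27}{64})^2<\frac12$, and
$$\Delta\le13w-11w^2-\tfrac{11}2+8p.$$
If $p\le\frac15$, this is at most $\frac{169}{44}-\frac{11}2+\frac85<0$. If $p\ge\frac15$, use $(11w-3)^2\ge0$ to bound it by
$$7(1-p)^4+\tfrac9{11}-\tfrac{11}2+8p.$$
This function is convex, and it is negative at both $p=\frac15$ and $p=\frac12$.
\end{proof}

\end{document}
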